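\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cstar}{$\mathrm{C}^*$}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Strict comparison without rapid decay]{Strict comparison from spectral gap without rapid decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a finitely generated, infinite dimensional, simple, unital \cstar-algebra with a unique tracial state, whose generators have spectral gap for commutators. We prove that $A$ has strict comparison provided that the norm of a polynomial of degree $r$ in the generators is comparable to its $L^q$-norm for some $q=O(r)$. Consequently $A$ is selfless and has stable rank one. The hypothesis on norms is strictly weaker than rapid decay. It holds for twisted crossed products of \cstar-algebras with rapid decay by groups of finite Assouad--Nagata dimension acting by polynomial automorphisms. The main step is a Khintchine type inequality whose constant remains bounded as the order of the moment grows.
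\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a $\mathrm{II}_1$ factor, the trace decides whether one projection is subequivalent to another. Strict comparison is the corresponding property for positive elements of a \cstar-algebra. It is not automatic, even for simple nuclear algebras with a unique trace, as Villadsen's examples show \cite{Vil}. For non-nuclear algebras, it was long unknown in the most basic cases. The reduced \cstar-algebra of the free group on two generators was settled only recently, by Amrutam, Gao, Kunnawalkam Elayavalli and Patchell \cite{AGKP}, using Robert's notion of a selfless \cstar-algebra \cite{Rob}. Whether every simple reduced group \cstar-algebra has strict comparison is the content of \cite[Problem XCI]{STW}.

Much of the subsequent progress follows one of two routes. The first is dynamical, and rests on a strong form of ping-pong. It was developed by Ozawa \cite{Oza} and applied to linear groups by Vigdorovich \cite{Vig}. The second is analytic: one establishes freeness in the trace and then transfers it to the norm by means of rapid decay. The closest predecessor of the present paper is the work of Amrutam, Chen and Wasilewski \cite{ACW}. They prove that a finitely generated, infinite dimensional tracial \cstar-algebra is selfless if its generators have spectral gap for commutators and it has rapid decay. They also treat all finitely generated \cstar-simple groups with rapid decay.

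Rapid decay is a restrictive condition. For a group, a single amenable subgroup of superpolynomial growth rules it out \cite{Jol}. In particular, it is not preserved by crossed products by $\mathbb Z$. Here we replace it by the inequality
\[
 \|z\|\le C\,\tau(|z|^{q})^{1/q},\qquad q=Cr,
\]
for self-adjoint polynomials $z$ of degree $r$. By analogy with approximation theory, we call this a linear Nikol'skii inequality. It allows the ratio $\|z\|/\|z\|_2$ to be exponentially large in $r$. Under this inequality and spectral gap, we show that selflessness is equivalent to simplicity together with uniqueness of the trace.

We use the Gaussian combinations of random words from \cite{ACW}, whose moments are sums over pairings. In that paper, as in \cite{BBvH}, crossing and noncrossing pairings are treated separately, and each crossing pairing is exponentially small in the word length. This does not suffice at our moment order, where the number of pairings is superexponential in the word length. We show instead that the exponent improves in proportion to the number of mutually crossing chords. Pairings with few mutually crossing chords are only exponentially numerous. We do not show that they disappear, but control them by distributing the Gaussian element over orthogonal pieces of the target.

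The use of Gaussian elements to obtain comparison goes back to Haagerup and Thorbj\o rnsen \cite{HT}. The strategy of comparing tracially and then absorbing a small remainder is familiar from the nuclear theory, see for example \cite{Win}.

We do not solve \cite[Problem XCI]{STW} in full. Our argument needs both spectral gap and the linear bound on $q$. Thus it extends the general criterion \cite[Theorem 1.1]{ACW}, but does not recover the inner amenable cases of \cite[Theorem 1.2]{ACW}.

\subsection*{Summary of the paper}
Section~\ref{sec:prelim} contains the definitions and two consequences of spectral gap. In Section~\ref{sec:cross} we estimate words with many mutually crossing letters, \textbf{Lemma~\ref{lem:cross}}. This leads in Section~\ref{sec:mom} to the moment inequality, \textbf{Proposition~\ref{prop:mom}}. In Section~\ref{sec:comp} we show that a non-zero positive element absorbs elements of sufficiently small trace, \textbf{Proposition~\ref{prop:small}}, and deduce the main result, \textbf{Theorem~\ref{thm:main}}. Section~\ref{sec:appl} verifies the Nikol'skii inequality for a class of twisted crossed products, \textbf{Proposition~\ref{prop:AN}}, and applies the theorem to them, \textbf{Corollary~\ref{cor:cp}}.

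\section{Preliminaries}\label{sec:prelim}

Until the end of Section~\ref{sec:comp}, $A=\mathrm C^*(1,x_1,\dots,x_n)$ is an infinite dimensional \cstar-algebra generated by self-adjoint contractions, and $\tau$ is a faithful tracial state on $A$. We write $M$ for the von Neumann algebra generated by $A$ on $L^2=L^2(A,\tau)$, and put $\|a\|_q=\tau(|a|^q)^{1/q}$. The span of the monomials of degree at most $r$ in the $x_j$ is denoted by $V_r$. Elements of $\bigcup_rV_r$ are called polynomials.

\subsection{Comparison and selflessness}

For positive elements $a,b$ of $A\otimes\mathcal K$, write $a\precsim b$ if $a$ is a norm limit of elements $v^*bv$. We use freely that $a+b\precsim a\oplus b$, with equivalence when $ab=0$, and that every positive element of $\overline{b(A\otimes\mathcal K)b}$ is subequivalent to $b$. We also have
\begin{equation}\label{eq:cut}
 a\le b+\varepsilon1\quad\Longrightarrow\quad(a-\varepsilon)_+\precsim b,
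\end{equation}
as one sees by multiplying $a-\varepsilon1\le b$ on both sides by $(a-\varepsilon)_+$.

Put $d_\tau(a)=\lim_k(\tau\otimes\Tr)(a^{1/k})$. The algebra $A$ has \emph{strict comparison with respect to $\tau$} if $d_\tau(a)<d_\tau(b)$ implies $a\precsim b$. It is enough to check this in the matrix algebras over $A$.

The pair $(A,\tau)$ is \emph{selfless} if the diagonal embedding of $A$ into a norm ultrapower extends to a trace-preserving embedding of the reduced free product $(A,\tau)*(A,\tau)$. We need only the following results of Robert. The first is \cite[Theorem 3.1]{Rob}. The second is more recent, and we quote it from \cite[Section 1]{ACW}. Neither is used in our proof of strict comparison.

\begin{theorem}[Robert]\label{thm:Rob}\leavevmode
\begin{enumerate}
\item If $(A,\tau)$ is selfless, then $A$ is simple, $\tau$ is its only tracial state, and $A$ has stable rank one and strict comparison with respect to $\tau$.
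\item An infinite dimensional simple unital \cstar-algebra with a unique tracial state, and with strict comparison with respect to that state, is selfless.
\end{enumerate}
\end{theorem}

Suppose that $A$ is simple and that $\tau$ is its only tracial state. By Haagerup and Zsid\'o \cite{HZ}, $\tau(a)1$ lies in the norm closed convex hull of the unitary conjugates of $a$, for every $a\in A$. Averaging successively, we obtain for each finite $F\subset A$ and $\varepsilon>0$ a random unitary $u\in A$, taking finitely many values, such that
\begin{equation}\label{eq:Dix}
 \|\E\,u^*au-\tau(a)1\|<\varepsilon,\qquad a\in F.
\end{equation}

\subsection{Spectral gap and the Nikol'skii inequality}

\begin{definition}\label{def:main}
The generators $x_1,\dots,x_n$ have \emph{spectral gap} if there is $K>0$ such that
\[
 \|a-\tau(a)1\|_2^2\le K\sum_{j=1}^n\|ax_j-x_ja\|_2^2,\qquad a\in A.
\]
They satisfy a \emph{linear Nikol'skii inequality} if there is $C\ge1$ such that, for infinitely many $r$,
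\begin{equation}\label{eq:LN}
 \|z\|\le C\|z\|_{Cr},\qquad z=z^*\in V_r.
\end{equation}
They have \emph{rapid decay} if there are $K,s>0$ such that $\|z\|\le K(1+r)^s\|z\|_2$ for all $r$ and all $z\in V_r$.
\end{definition}

Increasing $C$ preserves \eqref{eq:LN}, so we take it to be an even integer. Rapid decay implies \eqref{eq:LN}, since applying it to $z^r$ gives $\|z\|\le(K(1+r^2)^s)^{1/r}\|z\|_{2r}$.

From now until the end of Section~\ref{sec:comp} we assume spectral gap. The defining inequality extends to $L^2$, so $M$ is a $\mathrm{II}_1$ factor without property $\Gamma$.

\subsection{A random walk on the unitary group}

Following \cite{ACW}, put $u_j=e^{ix_j}$ and
\[
 \mu=\frac12\delta_1+\frac1{4n}\sum_{j=1}^n(\delta_{u_j}+\delta_{u_j^*}).
\]
The convolution powers $\mu^{*\ell}$ are invariant under taking adjoints. The next lemma is used in \cite{ACW}, where the second part is deduced from \cite[Lemma 2.10]{DI}. We include a proof.

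\begin{lemma}\label{lem:gap}
There is $\rho\in(0,1)$ such that
\begin{enumerate}
\item $\|\int uau^*\,d\mu(u)\|_2\le\rho\|a\|_2$ whenever $\tau(a)=0$;
\item $\|\int u\otimes\bar u\,d\mu(u)\|\le\rho$ on $L^2\otimes\overline{L^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a unitary representation $\pi$ of the group generated by the $u_j$, the operator $\pi(\mu)$ is a positive contraction, and
\[
 \langle(1-\pi(\mu))\xi,\xi\rangle=\frac1{4n}\sum_j\|\pi(u_j)\xi-\xi\|^2.
\]
Thus in each case it suffices to rule out almost invariant unit vectors.

For $s,t\in[-1,1]$ we have $|s-t|\le2|e^{is}-e^{it}|$. Joint functional calculus for left and right multiplication by $x_j$ gives $\|[a,x_j]\|_2\le2\|[a,u_j]\|_2$. This proves (1).

If (2) fails, there are Hilbert--Schmidt operators $T_k$ on $L^2$, of Hilbert--Schmidt norm one, which asymptotically commute with the $u_j$ in that norm. The states $\varphi_k=\Tr(\,\cdot\,T_kT_k^*)$ are asymptotically invariant under $\Ad u_j$. Write $\varphi_k|_M=\tau(\,\cdot\,h_k^2)$ with $h_k\in L^2$ positive. By the Powers--St\o rmer inequality, the unit vectors $h_k$ are asymptotically invariant, so $h_k\to1$ by (1).

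A weak$^*$ cluster point $\varphi$ of $(\varphi_k)$ therefore extends $\tau$, and its centraliser contains each $u_j$. The $u_j$ generate $M$, so the Cauchy--Schwarz inequality shows that the centraliser contains $M$. By Connes' theorem \cite{Con}, $M$ is hyperfinite. It then has property $\Gamma$, a contradiction.
\end{proof}

\begin{remark}\label{rem:trunc}
A unitary $U$ in the support of $\mu^{*\ell}$ is a product of $\ell$ exponentials. Fix such a product, expand it in power series, and let $\widetilde U\in V_{6\ell}$ be the sum of the terms of total degree at most $6\ell$. Then
\[
 \|U-\widetilde U\|\le\sum_{k>6\ell}\frac{\ell^k}{k!}\le\sum_{k>6\ell}\Big(\frac{e\ell}{k}\Big)^k\le2^{-6\ell}.
\]
\end{remark}

\section{Pairings with many crossings}\label{sec:cross}

A \emph{pairing} of $\{1,\dots,2q\}$ is a partition into two-element sets, called chords. Two chords \emph{cross} if their endpoints alternate. The \emph{crossing number} of a pairing is the largest size of a family of chords in which any two cross. In particular, a noncrossing pairing has crossing number one.

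\begin{lemma}\label{lem:count}
At most $(2j)^{2q}$ pairings of $\{1,\dots,2q\}$ have crossing number at most $j$.
\end{lemma}

\begin{proof}
By Chen, Deng, Du, Stanley and Yan \cite{CDDSY}, these pairings are in bijection with certain sequences of $2q+1$ Young diagrams. The sequences begin and end with the empty diagram, each diagram has at most $j$ rows, and each step adds or removes one box. There are at most $2j$ possibilities for each step.
\end{proof}

In a family of mutually crossing chords, all left endpoints precede all right endpoints, and the right endpoints occur in the same order as the left ones. The following lemma deals with words of this shape. The Cauchy--Schwarz step is of the kind used for quasirandom groups \cite{Gow}.

\begin{lemma}\label{lem:cross}
Let $k,\ell\ge1$, and let $U_1,\dots,U_{2k}$ be independent with law $\mu^{*\ell}$. For all contractions $y_i,y_i'\in A$,
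\[
 \big|\E\,\tau\big(U_1y_1\cdots U_{2k}y_{2k}\;U_1^*y_1'\cdots U_{2k}^*y_{2k}'\big)\big|\le\sqrt2\,\rho^{k\ell/2}.
\]
\end{lemma}

\begin{proof}
The expectation is linear in each $y_i$ and each $y_i'$. By the Russo--Dye theorem, we may assume that they are unitary. Write the word as $PQP'Q'$, where
\begin{align*}
 P&=U_1y_1\cdots U_ky_k,& Q&=U_{k+1}y_{k+1}\cdots U_{2k}y_{2k},\\
 P'&=U_1^*y_1'\cdots U_k^*y_k',& Q'&=U_{k+1}^*y_{k+1}'\cdots U_{2k}^*y_{2k}'.
\end{align*}
The pairs $(P,P')$ and $(Q,Q')$ are independent. Let $(R,R')$ be a further independent copy of $(P,P')$. Since $\|Q'\|_2=1$,
\begin{equation}\label{eq:CS}
 |\E\,\tau(PQP'Q')|^2\le\E_Q\big\|\E_{P,P'}\,PQP'\big\|_2^2
 =\E\,\tau\big(Q^*(R^*P)Q\,P'R'^*\big).
\end{equation}

The map $z\mapsto\E\,Q^*zQ$ is a composition of inner automorphisms and $k\ell$ averages over $\mu$. By Lemma~\ref{lem:gap}(1),
\[
 \|\E\,Q^*zQ-\tau(z)1\|_2\le\rho^{k\ell}\|z\|_2.
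\]
Apply this with $z=R^*P$. As $P'R'^*$ is unitary, the right side of \eqref{eq:CS} is at most $\rho^{k\ell}+\E|\tau(R^*P)|$.

Finally, $\E(P\otimes\bar P)$ is a product of unitaries and $k\ell$ copies of the operator in Lemma~\ref{lem:gap}(2). Hence
\[
 \E|\tau(R^*P)|^2=\big\|\E(P\otimes\bar P)(1\otimes\bar1)\big\|^2_{L^2\otimes\overline{L^2}}\le\rho^{2k\ell}.
\]
The right side of \eqref{eq:CS} is therefore at most $2\rho^{k\ell}$.
\end{proof}

\section{Moments of Gaussian elements}\label{sec:mom}

For a random element $Z$ of $A$, write $\tn{Z}_q=(\E\,\tau(|Z|^q))^{1/q}$. These are the $L^q$-norms of the trace $\E\otimes\tau$, so they satisfy H\"older's inequality.

Let $(\Omega,p)$ be a finite probability space and let $W_1,\dots,W_m\colon\Omega\to A$. Take independent standard complex Gaussian variables $\gamma_{i,\omega}$, for $1\le i\le m$ and $\omega\in\Omega$. The \emph{Gaussian elements} associated to the family $(W_i)$, and their \emph{fluctuation}, are
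\[
 X_i=\sum_{\omega\in\Omega}\sqrt{p_\omega}\,\gamma_{i,\omega}W_i(\omega),
 \qquad
 Z=\frac1m\sum_{i=1}^m\big(X_i^*X_i-\E\,W_i^*W_i\big).
\]
Note that $\E\,X_i^*X_i=\E\,W_i^*W_i$. Wick's formula expresses $\E\,\tau((X_i^*X_i)^q)$ as a sum of $q!$ terms, each an average of traces of products of $2q$ values of $W_i$ or $W_i^*$. This gives the crude bound
\begin{equation}\label{eq:crude}
 \tn{X_i}_{2q}\le\sqrt q\,\max_\omega\|W_i(\omega)\|.
\end{equation}
Inserting a long random word removes the dependence on $q$.

\begin{proposition}\label{prop:mom}
For every $L\ge1$ there is a constant $C_1$, depending only on $L$ and $\rho$, with the following property. Let $c_1,\dots,c_m,d$ be random contractions in $A$ on a finite probability space. Let $U$ have law $\mu^{*\ell}$ and be independent of $(c_1,\dots,c_m,d)$. Put $W_i=c_iUd$, and suppose that $0<\beta\le1$ and
\[
 \|\E\,W_i^*W_i\|\le\beta,\qquad\|\E\,W_iW_i^*\|\le\beta/m,\qquad1\le i\le m.
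\]
Then, for every even integer $q$ with $2\le q\le L\ell$, the fluctuation satisfies
\[
 \tn{Z}_q\le C_1(\beta/m)^{3/4}.
\]
\end{proposition}

\begin{proof}
Put $\sigma=\beta/m$ and $I=\{1,\dots,m\}\times\Omega$. For $s=(i,\omega)\in I$, let $A_s\in M_{m,1}(A)$ be the column with $\sqrt{p_\omega/m}\,W_i(\omega)$ in position $i$ and zeros elsewhere. With $T_{st}=A_s^*A_t$, we have
\[
 Z=\sum_{s,t\in I}(\bar\gamma_s\gamma_t-\delta_{st})T_{st}.
\]
Wick's formula gives
\begin{equation}\label{eq:Wick}
 \E\,\tau(Z^q)=\sum_\pi w(\pi),\qquad
 w(\pi)=\sum_{s_1,\dots,s_q\in I}\tau\big(T_{s_1s_{\pi(1)}}\cdots T_{s_qs_{\pi(q)}}\big).
\end{equation}
Here $\pi$ ranges over the permutations of $\{1,\dots,q\}$ without fixed points; the others cancel because of the centring. Each variable $s_k$ occurs in two of the $2q$ subscript positions, and joining these positions identifies $\pi$ with a pairing. No chord joins the two subscripts of a single factor. We estimate $w(\pi)$ in two ways.

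We first show that
\begin{equation}\label{eq:first}
 |w(\pi)|\le\sigma^q.
\end{equation}
This is the argument of Buchholz \cite{Buc}, applied to the four norms of Haagerup and Pisier \cite{HP}. The hypotheses give
\[
 \Big\|\sum_sA_s^*A_s\Big\|\le\beta,\qquad\Big\|\sum_sA_sA_s^*\Big\|\le\beta/m^2.
\]
Consider the following arrangements of the elements $T_{st}$.
\begin{enumerate}
\item The matrix $[T_{st}]_{s,t}$ has norm $\|\sum_sA_sA_s^*\|\le\sigma$.
\item The row containing all the $T_{st}$ has norm at most $\sigma$, since
\[
 \sum_{s,t}T_{st}T_{st}^*=\sum_sA_s^*\Big(\sum_tA_tA_t^*\Big)A_s\le\sigma^21.
\]
\item The column containing all the $T_{st}$ has the same norm, since $T_{st}^*=T_{ts}$.
\item The transposed matrix $[T_{st}]_{t,s}$ has norm at most $\sigma$. Indeed, it is block diagonal with respect to the sets $I_i=\{i\}\times\Omega$, and $\|\sum_{s\in I_i}A_s^*A_s\|\le\sigma$. For unit vectors $(\xi_s),(\eta_t)\in\ell^2(I_i)\otimes L^2$, it follows that
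\[
 \Big|\sum_{s,t\in I_i}\langle A_t\xi_s,A_s\eta_t\rangle\Big|
 \le\Big(\sum_{s,t\in I_i}\|A_t\xi_s\|^2\Big)^{1/2}\Big(\sum_{s,t\in I_i}\|A_s\eta_t\|^2\Big)^{1/2}\le\sigma.
\]
\end{enumerate}
For $0\le k\le q$, let $H_k$ be $L^2$ tensored with one copy of $\ell^2(I)$ for each chord joining one of the first $k$ factors to a later factor. Thus $H_0=H_q=L^2$. The $k$th factor defines an operator $H_k\to H_{k-1}$ as follows. A subscript is an input index if its chord goes to a later factor, and an output index otherwise. On the remaining copies of $\ell^2(I)$ the operator is the identity. Up to the order of tensor factors, this is an amplification of one of (1)--(4). The product of these $q$ operators is $\sum T_{s_1s_{\pi(1)}}\cdots T_{s_qs_{\pi(q)}}$, which proves \eqref{eq:first}.

Next, suppose that $\pi$ has crossing number $j$. We claim that
\begin{equation}\label{eq:second}
 |w(\pi)|\le2\rho^{\ell(j-1)/4}.
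\end{equation}
Let $\omega_1,\dots,\omega_q$ be independent samples from $\Omega$. Then
\[
 w(\pi)=m^{-q}\sum\E\,\tau\Big(\prod_{k=1}^qW_{i_k}(\omega_k)^*\,W_{i_{\pi(k)}}(\omega_{\pi(k)})\Big),
\]
where the sum is over the tuples $(i_1,\dots,i_q)$ with $i_k=i_{\pi(k)}$ for all $k$. There are at most $m^q$ such tuples. Each expectation has modulus at most one, which settles the case $j=1$.

If $j\ge2$, choose $2\lfloor j/2\rfloor$ mutually crossing chords. Condition on all the values of $c_i$ and $d$, and on the unitaries $U(\omega_k)$ belonging to the other chords. The unitaries belonging to the chosen chords remain independent with law $\mu^{*\ell}$, and the expressions between their occurrences are fixed contractions. By traciality and the symmetry of $\mu^{*\ell}$, Lemma~\ref{lem:cross} applies. It bounds the conditional expectation by $\sqrt2\rho^{\ell\lfloor j/2\rfloor/2}$, and \eqref{eq:second} follows.

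Put $\theta=\rho^{1/(4L)}$. Since $\ell\ge q/L$, the two estimates give
\[
 |w(\pi)|\le2\min\{\sigma,\theta^{j-1}\}^q\le2\big(\sigma^{3/4}\theta^{(j-1)/4}\big)^q.
\]
By \eqref{eq:Wick} and Lemma~\ref{lem:count},
\[
 \E\,\tau(Z^q)\le2\sum_{j=1}^q\big(4j^2\sigma^{3/4}\theta^{(j-1)/4}\big)^q.
\]
As $(2q)^{1/q}\le2$, we may take $C_1=8\max_{j\ge1}j^2\theta^{(j-1)/4}$.
\end{proof}

\section{Strict comparison}\label{sec:comp}

\subsection{Absorbing elements of small trace}

We begin with a standard way of dividing a positive element in trace. We use the same letter $\tau$ for $\tau\otimes\Tr$.

\begin{lemma}\label{lem:split}
Let $b\in M_N(A)$ be positive and non-zero. Let $t_1,\dots,t_m>0$ satisfy $\sum_it_i<d_\tau(b)$, and let $\varepsilon>0$. Then there are pairwise orthogonal positive contractions $b_i\in\overline{bM_N(A)b}$ with $|\tau(b_i)-t_i|<\varepsilon$.
\end{lemma}

\begin{proof}
The strong closure of $\overline{bM_N(A)b}$ is a corner of $M_N(M)$ whose unit has trace $d_\tau(b)$. This corner is diffuse, so it contains a positive contraction $z$ such that $\tau(f(z))=d_\tau(b)\int_0^1f$ for $f\in C_0((0,1])$. Choose functions $0\le f_i\le1$ in $C_0((0,1])$ with disjoint supports and with $\tau(f_i(z))=t_i$. By Kaplansky's theorem, $z$ is a strong limit of positive contractions $z'\in\overline{bM_N(A)b}$. Take $b_i=f_i(z')$ for a sufficiently good approximation.
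\end{proof}

\begin{proposition}\label{prop:small}
Suppose that $A$ is simple, that $\tau$ is its only tracial state, and that the generators have spectral gap and satisfy a linear Nikol'skii inequality. For every non-zero $b\in A_+$ there is $\alpha>0$ such that
\[
 (a-\tfrac12)_+\precsim b
\]
whenever $a\in A$ is a positive contraction with $\tau(a)<\alpha$.
\end{proposition}

\begin{proof}
Let $C$ be as in \eqref{eq:LN}, and let $C_1$ be given by Proposition~\ref{prop:mom} for $L=14C$. Put $t=d_\tau(b)\in(0,1]$. Choose $m$ so large that $\beta=t/m$ satisfies
\begin{equation}\label{eq:m}
 4CC_1(\beta/m)^{3/4}\le\beta/16.
\end{equation}
This is possible because the two sides have orders $m^{-3/2}$ and $m^{-1}$. Set
\[
 \alpha=\beta/m,\qquad C_2=4CC_1+2.
\]
By Lemma~\ref{lem:split}, there are orthogonal positive contractions $b_1,\dots,b_m\in\overline{bAb}$ with $\beta/2<\tau(b_i)<\beta$.

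Let $a$ be a positive contraction with $\tau(a)<\alpha$. By \eqref{eq:Dix}, there are finitely valued random unitaries $u$ and $v$ such that each $\E\,u^*b_iu$ has spectrum in $(\beta/2,\beta)$, and $\|\E\,vav^*\|<\alpha$. Approximate $b_i^{1/2}$, $u$ and $va^{1/2}$ by polynomial contractions $g_i$, $c$ and $d$, respectively. Here the $g_i$ are deterministic, while $c$ and $d$ take finitely many values. We can arrange that
\begin{gather}
 \|g_i^*g_i-b_i\|\le\frac{\beta}{16C_2},\qquad
 \frac\beta2\,1\le\E\,c^*g_i^*g_ic\le\beta1,\label{eq:c}\\
 \|\E\,dd^*\|\le\alpha,\qquad\|\E\,d^*d-a\|\le\frac18.\label{eq:d}
\end{gather}
These polynomials are now fixed.

Let $r$ be a large integer for which \eqref{eq:LN} holds. Put $\ell=\lfloor r/13\rfloor$ and $q=Cr$, so that $q\le L\ell$. Take $U$ with law $\mu^{*\ell}$, and realise $c,U,d$ independently on a finite probability space. Consider the two families
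\[
 W_i=g_icUd,\qquad W_i'=cUd,\qquad1\le i\le m,
\]
with fluctuations $Z$ and $Z'$, formed using the same Gaussian variables. Averaging first over $c$ in $W_i^*W_i$, and first over $d$ in $W_iW_i^*$, we obtain
\begin{equation}\label{eq:cov}
 \frac\beta2\Big(a-\frac18\Big)\le\E\,W_i^*W_i\le\beta1,\qquad\|\E\,W_iW_i^*\|\le\frac\beta m.
\end{equation}
Likewise $\|\E\,W_i'^*W_i'\|\le1$ and $\|\E\,W_i'W_i'^*\|\le1/m$. Proposition~\ref{prop:mom} therefore gives
\[
 \tn{Z}_q\le C_1(\beta/m)^{3/4},\qquad\tn{Z'}_q\le C_1.
\]

Replace $U$ by its truncation $\widetilde U$ from Remark~\ref{rem:trunc}. This gives families $\widetilde W_i,\widetilde W_i'$ and fluctuations $\widetilde Z,\widetilde Z'$. By \eqref{eq:crude} and H\"older's inequality,
\[
 \tn{Z-\widetilde Z}_q+\tn{Z'-\widetilde Z'}_q=O(q2^{-6\ell}),
\]
which tends to zero as $r\to\infty$. Also, $\widetilde Z$ and $\widetilde Z'$ take self-adjoint values in $V_{12\ell+r_0}$, where $r_0$ depends only on $g_i$, $c$ and $d$. Thus for sufficiently large $r$ they take values in $V_r$, and
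\begin{gather*}
 \tn{\widetilde Z}_q\le2C_1(\beta/m)^{3/4},\qquad\tn{\widetilde Z'}_q\le2C_1,\\
 \|\E\,\widetilde W_i^*\widetilde W_i-\E\,W_i^*W_i\|\le\beta/16,\qquad
 \|\E\,\widetilde W_i'^*\widetilde W_i'\|\le2.
\end{gather*}
By Markov's inequality, each of the events $\|\widetilde Z\|_q>4C_1(\beta/m)^{3/4}$ and $\|\widetilde Z'\|_q>4C_1$ has probability at most $2^{-q}\le1/4$. Fix a realisation of the Gaussian variables outside both events. Then \eqref{eq:LN} and \eqref{eq:m} give
\[
 \|\widetilde Z\|\le\beta/16,\qquad\|\widetilde Z'\|\le4CC_1.
\]

Let $Y_1,\dots,Y_m\in A$ be the resulting values of the Gaussian elements associated to $(\widetilde W_i')$. Those associated to $(\widetilde W_i)$ are $g_iY_i$. The bound on $\widetilde Z'$ shows that $\frac1m\sum_iY_i^*Y_i\le C_21$. Using \eqref{eq:c}, the bound on $\widetilde Z$, and \eqref{eq:cov}, we conclude that
\begin{align*}
 \frac1m\sum_iY_i^*b_iY_i
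 &\ge\frac1m\sum_iY_i^*g_i^*g_iY_i-\frac\beta{16}\\
 &\ge\frac1m\sum_i\E\,W_i^*W_i-\frac{3\beta}{16}
 \;\ge\;\frac\beta2\Big(a-\frac12\Big).
\end{align*}
By \eqref{eq:cut},
\[
 (a-\tfrac12)_+\precsim\sum_iY_i^*b_iY_i\precsim\bigoplus_ib_i\sim\sum_ib_i\precsim b.\qedhere
\]
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $A=\mathrm C^*(1,x_1,\dots,x_n)$ be an infinite dimensional \cstar-algebra with a faithful tracial state $\tau$. Suppose that the self-adjoint generators $x_j$ have spectral gap and satisfy a linear Nikol'skii inequality. Then the following are equivalent.
\begin{enumerate}
\item $A$ is simple and $\tau$ is its only tracial state.
\item $A$ is simple, $\tau$ is its only tracial state, and $A$ has strict comparison with respect to $\tau$.
\item $(A,\tau)$ is selfless.
\end{enumerate}
In this case $A$ has stable rank one.
\end{theorem}

\begin{proof}
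By Theorem~\ref{thm:Rob}, it remains to show that (1) implies (2). Let $a,b\in M_N(A)_+$ satisfy $d_\tau(a)<d_\tau(b)$, and let $\varepsilon>0$. We show that $(a-2\varepsilon)_+\precsim b$.

By Lemma~\ref{lem:split}, there are non-zero orthogonal positive contractions $b_0,\dots,b_N$ in $\overline{bM_N(A)b}$ with $d_\tau(b_0)\ge\tau(b_0)>d_\tau(a)$. For $1\le i\le N$, choose a non-zero diagonal entry $b_i'\in A_+$ of $b_i$. Then $b_i'\precsim b_i$. Let $\alpha>0$ be the least of the constants given by Proposition~\ref{prop:small} for $b_1',\dots,b_N'$.

For some $\delta>0$, the spectral projection $1_{(\delta,1]}(b_0)$ has trace greater than $d_\tau(a)$. Comparison of projections in the factor $M_N(M)$ therefore gives $v_0\in M_N(M)$ with $a=v_0^*b_0v_0$. By Kaplansky's theorem, we can choose $v\in M_N(A)$ so that
\[
 y=a-v^*b_0v
\]
has $\tau(y^2)$ as small as we wish.

We have $y\le\varepsilon1+y^2/\varepsilon$. Moreover, a positive $N\times N$ matrix over $A$ is dominated by $N$ times its diagonal. Setting $a_i=(N/\varepsilon)(y^2)_{ii}\in A_+$, we get
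\begin{equation}\label{eq:rem}
 a\le v^*b_0v+\diag\big((a_1-\varepsilon)_+,\dots,(a_N-\varepsilon)_+\big)+2\varepsilon1.
\end{equation}
Choose $v$ so that $\tau(a_i)<2\varepsilon\alpha$ for all $i$. The contraction $a_i'=\min\{1,a_i/(2\varepsilon)\}$, defined by functional calculus, then has trace less than $\alpha$. Hence
\[
 (a_i-\varepsilon)_+\sim(a_i'-\tfrac12)_+\precsim b_i'\precsim b_i.
\]
It follows from \eqref{eq:rem} and \eqref{eq:cut} that
\[
 (a-2\varepsilon)_+\precsim b_0\oplus b_1\oplus\dots\oplus b_N\precsim b.
\]
Since $\varepsilon$ was arbitrary, $a\precsim b$.
\end{proof}

\begin{remark}
Amrutam, Jekel and Wasilewski showed that spectral gap together with rapid decay implies simplicity and uniqueness of the trace; see \cite[Section 1]{ACW}. Combined with their result, Theorem~\ref{thm:main} therefore contains \cite[Theorem 1.1]{ACW}.
\end{remark}

\section{Applications}\label{sec:appl}

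Let $G$ be a group with a finite symmetric generating set $S$, word length $|\cdot|$, and metric $(h,k)\mapsto|hk^{-1}|$. It has \emph{finite Assouad--Nagata dimension} if there are integers $d$ and $D$ with the following property. For every integer $r\ge1$, there is a partition of $G$ into sets of diameter at most $Dr$, coloured with $d+1$ colours, in which distinct sets of the same colour are more than $2r$ apart.

Let $B=\mathrm C^*(1,y_1,\dots,y_k)$, with $y_j$ self-adjoint contractions, have a faithful tracial state $\tau_B$. We allow $B=\mathbb C$. Let $\alpha$ be a trace-preserving action of $G$ on $B$. We call $\alpha$ \emph{polynomial} if each $\alpha_s(y_j)$ is a polynomial in $y_1,\dots,y_k$. Given a normalised cocycle $\omega\in Z^2(G,\mathbb T)$, let
\[
 A=B\rtimes_{\alpha,\omega,r}G
\]
be the reduced twisted crossed product, with its canonical faithful trace $\tau$ and unitaries $u_g$. As generators of $A$ we take the $y_j$ together with the real and imaginary parts of the $u_s$, $s\in S$.

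\subsection{The Nikol'skii inequality for crossed products}

The first step in the next proof is the operator norm localisation argument of \cite{CTWY}.

\begin{proposition}\label{prop:AN}
If $B$ has rapid decay, $G$ has finite Assouad--Nagata dimension and $\alpha$ is polynomial, then $A$ satisfies a linear Nikol'skii inequality.
\end{proposition}

\begin{proof}
Let $B_N$ denote the polynomials of degree at most $N$ in the $y_j$. Choose an integer $\Lambda\ge1$ with $\alpha_s(B_1)\subset B_\Lambda$ for $s\in S$. Then $\alpha_g(B_N)\subset B_{N\Lambda^{|g|}}$, and every element of $V_r$ has the form $\sum_{|g|\le r}b_gu_g$ with $b_g\in B_{r\Lambda^r}$.

Represent $A$ regularly on $\ell^2(G)\otimes L^2(B,\tau_B)$. The $(h,h')$ entry of $\sum_gb_gu_g$ is a unimodular multiple of $\alpha_{h^{-1}}(b_{hh'^{-1}})$. For $F\subset G$, let $1_F$ be the projection onto $\ell^2(F)\otimes L^2(B,\tau_B)$.

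Let $z=z^*\in V_r$, and take a coloured partition as above. For distinct sets $F$ of the same colour, the operators $z1_F$ have orthogonal supports and orthogonal ranges. Summing over the colours gives
\begin{equation}\label{eq:loc}
 \|z\|^2\le(d+1)\sup_F\|1_Fz^21_F\|.
\end{equation}

Fix a set $F$ of the partition and a point $h_0\in F$. Apply $\alpha_{h_0}$ to each entry of $1_Fz^21_F$, and call the resulting positive matrix $y\in M_F(B)$. This changes neither its norm nor the traces of its powers. Since $|h_0h^{-1}|\le Dr$ for $h\in F$, the entries of $y$ lie in $B_N$ with $N=2r\Lambda^{(D+2)r}$. Rapid decay, applied to the entries of $y^r$, yields
\[
 \|y\|^r\le\Big(\sum_{h,h'\in F}\|(y^r)_{hh'}\|^2\Big)^{1/2}
 \le K(1+rN)^s\,\big((\Tr\otimes\tau_B)(y^{2r})\big)^{1/2}.
\]
By Jensen's trace inequality for compressions \cite{BK},
\[
 (\Tr\otimes\tau_B)(y^{2r})\le(\Tr\otimes\tau_B)(1_Fz^{4r}1_F)=|F|\,\tau(z^{4r}).
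\]
Both $1+rN$ and $|F|\le(|S|+1)^{Dr}$ are at most exponential in $r$. Taking $r$th roots gives $\|y\|\le C'\|z\|_{4r}^2$, with $C'$ independent of $r$, $z$ and $F$. The result follows from \eqref{eq:loc}.
\end{proof}

\begin{remark}
Take $B=\mathrm C^*(\mathbb Z^2)$, and let $G=\mathbb Z$ act by a hyperbolic matrix. The group $\mathbb Z^2\rtimes\mathbb Z$ is amenable of exponential growth, so its \cstar-algebra does not have rapid decay \cite{Jol}. By Proposition~\ref{prop:AN}, it does satisfy a linear Nikol'skii inequality. The latter condition is therefore strictly weaker.
\end{remark}

\subsection{Selfless crossed products}

Following Effros \cite{Eff}, a non-trivial group $G$ is \emph{inner amenable} if its conjugation representation on $\ell^2(G\setminus\{e\})$ has almost invariant vectors. For example, an icc group with property (T) is not inner amenable.

\begin{corollary}\label{cor:cp}
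In the setting of Proposition~\ref{prop:AN}, suppose that $G$ is infinite and not inner amenable. Suppose also that, for some $K>0$,
\[
 \|b-\tau_B(b)1\|_2^2\le K\Big(\sum_j\|[b,y_j]\|_2^2+\sum_{s\in S}\|\alpha_s(b)-b\|_2^2\Big),\qquad b\in B.
\]
If $A=B\rtimes_{\alpha,\omega,r}G$ is simple and has a unique tracial state, then it is selfless, and has strict comparison and stable rank one.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main} and Proposition~\ref{prop:AN}, we need only check spectral gap. Let $a=\sum_gb_gu_g$ be a finite sum, and put $\xi(g)=\|b_g\|_2$ for $g\ne e$. Then
\[
 \|a-\tau(a)1\|_2^2=\|b_e-\tau_B(b_e)1\|_2^2+\|\xi\|^2.
\]
The coefficient of $u_sau_s^*$ at $sgs^{-1}$ has $2$-norm $\|b_g\|_2$. Hence conjugation by $s$ moves $\xi$ by at most $\|[a,u_s]\|_2$. As $G$ is not inner amenable, $\|\xi\|^2$ is bounded by a constant times $\sum_s\|[a,u_s]\|_2^2$.

Comparing coefficients at $e$ gives $\|[b_e,y_j]\|_2\le\|[a,y_j]\|_2$ and $\|\alpha_s(b_e)-b_e\|_2\le\|[a,u_s]\|_2$. The hypothesis on $B$ thus bounds the other term. Finally, commutators with $u_s$ are controlled by commutators with its real and imaginary parts.
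\end{proof}

The inequality in Corollary~\ref{cor:cp} holds whenever either the generators of $B$ or the action $\alpha$ has spectral gap. It holds trivially when $B=\mathbb C$. In that case, if $G$ is \cstar-simple, then $\mathrm C^*_r(G,\omega)$ is simple with a unique trace for every $\omega$ \cite{BKKO,BrK}. We conclude that all reduced twisted group \cstar-algebras of a non-trivial, finitely generated, \cstar-simple group are selfless, provided that the group is not inner amenable and has finite Assouad--Nagata dimension.

\end{document}
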